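# Projective regularity can end at any level: an inaccessible cardinal suffices

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we construct, from one inaccessible cardinal, a generic extension of $L$ in which all $\mathbf\Sigma^1_n$ sets are Lebesgue measurable and have the Baire and Ramsey properties, while the reals have a good lightface $\Delta^1_{n+1}$ wellorder. Both the hypothesis and the complexity of the wellorder are optimal. For $n\ge5$, the known models of measurability together with such a wellorder used $n-2$ Woodin cardinals.

## 1. Introduction

For $n\ge 3$ consider the statement

> $(R_n)$ Every $\mathbf\Sigma^1_n$ set of reals is Lebesgue measurable and has the Baire property, and the reals have a lightface $\Delta^1_{n+1}$ wellorder.

A wellorder of the reals is not measurable, so its projective level cannot be lowered.

**Previous results.**

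- By Shelah [Sh], $(R_n)$ implies that $\omega_1$ is inaccessible in $L$.
- Friedman obtained $(R_3)$ and $(R_4)$ by refinements of Jensen coding [F, Theorem 8.51]. As explained in [HM], that method stops at the fourth level.
- For general $n$, Friedman and Schindler [FS] used finitely many strong cardinals, their number growing with $n$. They made the $\mathbf\Sigma^1_n$ sets universally Baire, with a wellorder that is $\Delta^1_{n+1}$ in a real parameter. They asked whether $(R_n)$ implies the corresponding level of determinacy.
- In 2026, Hoffelner and Müller [HM] and Hoffelner [H] forced $(R_n)$, with various additional properties, over $M_{n-2}$, the canonical inner model with $n-2$ Woodin cardinals.

Friedman and Schrittesser [FSr, Chapter 1] conjectured that a Mahlo cardinal, or less, suffices to make the standard regularity properties hold up to prescribed projective levels and fail at the next ones, subject to the known implications. Partial results at low levels are in [FFK].

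**New results.**

**Theorem A.** Let $n\ge3$, and suppose that $L$ has an inaccessible cardinal. There is a set-generic extension $W$ of $L$ satisfying ZFC + GCH in which:

1. every $\mathbf\Sigma^1_n$ set is Lebesgue measurable, has the Baire property, is completely Ramsey, and is Sacks-, Silver-, Miller- and Laver-measurable;
2. the reals have a good lightface $\Delta^1_{n+1}$ wellorder, and each of these seven properties fails for a lightface $\Delta^1_{n+1}$ set.

**Corollary B.** For every $n\ge3$, ZFC + $(R_n)$ is equiconsistent with ZFC + "there is an inaccessible cardinal". If these theories are consistent, $(R_n)$ does not imply even $\Pi^1_1$-determinacy.

The corollary follows from [Sh] and [Ha], since $0^\#$ does not exist in $W$. Theorem A also proves the Friedman–Schrittesser conjecture for the seven properties they list, whenever all prescribed levels equal one $n\ge3$. We do not treat unequal levels or the perfect set property. The same proof gives:

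**Theorem C.** Under the same hypothesis, some generic extension of $L$ satisfies ZFC + $V=L(\mathbb R)$ + "all projective sets have the seven properties".

**Method.** The key idea comes from the work of Kanovei and Lyubetsky on separation [KL], and goes back to Harrington and Kanovei. One builds the parameter of a product forcing in $L$ so that it is definable at one level and generic for all lower levels. Low-level truth is then governed by an auxiliary forcing with much more symmetry than the actual one, while the next level detects which factors are present.

Our factors must keep $\omega_1$ inaccessible to reals. They are a simple form of Jensen coding [BJW], developed from scratch in §2. The model retains only some factors, and the pattern of retained factors codes the model itself, as in [JS]. In place of the permutations of [KL], we saturate the model with copies of its own possible extensions. This gives a homogeneity theorem in the style of Robinson's model-theoretic forcing.

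**Conventions.** Let $\kappa$ be the least inaccessible of $L$. The notations $\aleph_\alpha$, $\nu^+$ and $\operatorname{cf}$ always refer to $L$. Tuples of bounded objects are coded canonically by sets of ordinals. The *index* of an element of $L[Z]$ is its position in the canonical wellorder. Generics over class models are understood in the usual way.

We use Shoenfield absoluteness and the following standard facts [J].

- The product lemma. In particular, if $H$ is generic over $N\supseteq M$ for a poset in $M$, then every set of ordinals in $N\cap M[H]$ is in $M$.
- If $a\in M[K]$ is a set of ordinals, then $M[a]$ is a generic extension of $M$, and $M[K]$ is an extension of $M[a]$ by a poset no larger than the original one.
- If $|R|\le\theta$, then $R\times\mathrm{Col}(\omega,\theta)$ is equivalent to $\mathrm{Col}(\omega,\theta)$.

## 2. The coding forcing

### 2.1 Definitions

Work in $L$. A *level* is an uncountable cardinal below $\kappa$. All limit levels are singular. For a level $\nu$, let $S_\nu$ be the set of nonempty binary strings of length $<\nu^+$. For $\rho<\nu$ put
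$$I^\nu_\rho=\{\nu\cdot\zeta+\rho:0<\zeta<\nu^+\}.$$
These sets are disjoint, are unbounded in $\nu^+$, and omit $0$. In the following definitions, always make the $<_L$-least choice.

For each level $\nu$, fix unbounded sets $b^\nu_t\subseteq I^\nu_0$, for $t\in S_{\nu^+}$, with pairwise bounded intersections.

For each limit level $\mu$, fix a cofinal set $C_\mu\subseteq\mu$ of order type $\operatorname{cf}\mu$, consisting of successor cardinals above $\operatorname{cf}\mu$. For $t\in S_\mu$, let $\zeta(\mu,t)<\mu^+$ be the least $\zeta$ such that
$$\mu,C_\mu,t\in L_\zeta\quad\text{and}\quad L_\zeta\models \mathrm{ZFC}^-+\text{“}t\text{ has cardinality}\le\mu\text{”}.$$
By recursion along $<_L$, choose $f^\mu_t\in\prod_{\nu\in C_\mu}I^\nu_{\operatorname{cf}\mu}$ eventually strictly above

- every $f^\mu_s$ with $s<_Lt$, and
- every member of $L_{\zeta(\mu,t)}\cap\prod_{\nu\in C_\mu}\nu^+$.

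This is possible because there are at most $\mu$ such functions: enumerate them and, at $\nu$, exceed the first $\nu$ of them.

Let $\delta$ be a successor level. A condition $p\in J_\delta$ consists of pairs $(p_\nu,F^p_\nu)$, indexed by a bounded, possibly empty, initial segment of the levels $\ge\delta$. Say that $p$ *marks* $t\in S_\mu$ at the limit level $\mu$ if $p_\nu(f^\mu_t(\nu))$ is defined and equals $1$ for cofinally many $\nu\in C_\mu$. We require:

- **(C1)** $p_\nu\in S_\nu$.
- **(C2)** $F^p_\nu$ is a set of at most $\nu$ nonempty initial segments of $p_{\nu^+}$. It is empty if $\nu^+\notin\operatorname{dom}p$.
- **(C3)** If $p$ marks $t$ at $\mu$, then $\mu\in\operatorname{dom}p$ and $t\subseteq p_\mu$.

A string extending $p_\nu$ *obeys the restraints* $F^p_\nu$ if it is $0$ at all new positions in $\bigcup\{b^\nu_t:t\in F^p_\nu\}$. Put $q\le p$ if, for every $\nu\in\operatorname{dom}p$, the string $q_\nu$ extends $p_\nu$ and obeys $F^p_\nu$, and $F^q_\nu\supseteq F^p_\nu$. The bit $p_\nu(0)$ is the *tag* at $\nu$.

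We often use two observations.

**Padding.** We may extend a condition by appending zeros to its strings and adding further levels whose strings are zero except for arbitrary tags. This creates no marks.

**Unions.** Two conditions are compatible iff, at each common level, their strings are comparable and the longer obeys the restraints of the shorter. In that case, taking longer strings and unions of restraints gives a common extension. It satisfies (C3) because anything it marks is marked by one of the two conditions.

Now let $b\subseteq\kappa$, and let $d$ assign to each *coordinate* $\xi\in b$ a successor level $d(\xi)>\xi$. A *place* is a pair $(\xi,\nu)$ with $\xi\in b$ and $\nu\ge d(\xi)$ a level. Let $B$ be a partial function from places to $2$. All these objects are in $L$.

The poset $P(b,d,B)$ consists of the $p\in\prod_{\xi\in b}J_{d(\xi)}$ whose levels have a common bound below $\kappa$ and whose tags agree with $B$ wherever both are defined. We regard $p$ as a function on a set of places, so $p\in L_\kappa$. We omit $B$ when it is empty. Padding and unions work coordinatewise.

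### 2.2 Decoding

Given $r:\delta^+\to2$, define $r_\nu=\operatorname{dec}_\nu(r):\nu^+\to2$ for levels $\nu\ge\delta$. Put $r_\delta=r$ and
$$r_{\nu^+}=\bigcup\{t\in S_{\nu^+}:r_\nu\text{ is eventually }0\text{ on }b^\nu_t\},$$
$$r_\mu=\bigcup\{t\in S_\mu:r_\nu(f^\mu_t(\nu))=1\text{ for cofinally many }\nu\in C_\mu\}.$$
If a union is not a function with the required domain, use the zero function instead. Up to level $\nu$, this is an absolute recursion from $r$ and $L_{\nu^{+++}}$.

**Lemma 1.** Let $G$ be generic for $P=P(b,d,B)$, and put $G^\xi_\nu=\bigcup_{p\in G}p^\xi_\nu$. Then $G^\xi_\nu=\operatorname{dec}_\nu(G^\xi_{d(\xi)})$. A condition $p\in P$ is in $G$ iff, at each of its places, $G^\xi_\nu$ extends $p^\xi_\nu$ and obeys its restraints. Thus $G$ is determined by its *base strings* $G^\xi_{d(\xi)}$.

*Proof.* Suppress $\xi$. By padding, $G_\nu$ has length $\nu^+$.

Let $t\in S_{\nu^+}$. If $t\subseteq G_{\nu^+}$, some condition in $G$ has $t$ as a restraint, so $G_\nu$ is eventually $0$ on $b^\nu_t$. Otherwise take $p\in G$ with $p_{\nu^+}$ incompatible with $t$. For any $q\le p$, the at most $\nu$ restraints in $F^q_\nu$ affect only a bounded part of $b^\nu_t$. We can therefore put a $1$ arbitrarily high in $b^\nu_t$, and changing one level creates no marks. This proves the successor step.

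Let $\mu$ be a limit level and $t\in S_\mu$. By padding, some $p\in G$ is defined at $\mu$ and at all positions $f^\mu_t(\nu)$ on levels $\nu\ge d(\xi)$. If $G$ has cofinally many $1$'s at these positions, then $p$ marks $t$, so $t\subseteq G_\mu$.

It remains to mark arbitrarily long strings. Given $p$ with $\mu\in\operatorname{dom}p$, extend $p_\mu$ by zeros to a string $t$ so long that the function $\nu\mapsto\operatorname{lh}(p_\nu)$ on $C_\mu\cap\operatorname{dom}p$ belongs to $L_{\zeta(\mu,t)}$. For all large $\nu\in C_\mu$ we can then extend $p_\nu$ by zeros and one final $1$ at $f^\mu_t(\nu)$. This obeys the restraints, which concern only $I^\nu_0$. We check (C3).

- At $\mu$, the only new mark is $t$, because distinct $f^\mu_s$ are eventually different.
- Marks at $\mu'\ne\mu$ can be affected only if $\mu'<\mu$ and $C_\mu\cap\mu'$ is cofinal in $\mu'$. But then $\operatorname{cf}\mu'<\operatorname{cf}\mu$, so marks at $\mu'$ use different positions.

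Finally, suppose $p$ satisfies the criterion in the statement. By padding and unions, $p$ is compatible with every member of $G$, so $p\in G$. The converse is clear. ∎

### 2.3 Distributivity

The use of Skolem hulls in the next proof follows Jensen.

**Lemma 2.** If $\lambda$ is a successor level and $d(\xi)\ge\lambda$ for all $\xi\in b$, then $P=P(b,d,B)$ adds no $\lambda$-sequences of ordinals.

*Proof.* Fix $p_0$ and dense open sets $D_i$, $i<\lambda$. Let $x$ be the tuple of these data and $b,d,B,\lambda$. Let $\langle\gamma_i:i\le\lambda\rangle$ enumerate the first $\lambda+1$ ordinals $\gamma$ with $x\in L_\gamma\prec L_{\kappa^+}$. For levels $\nu\ge\lambda$ put
$$Y_i(\nu)=\operatorname{Hull}^{L_{\gamma_i}}\big((\nu+1)\cup\{x\}\cup\{\gamma_{i'}:i'<i\}\big),\qquad \chi_i(\nu)=Y_i(\nu)\cap\nu^+.$$
Each $\chi_i(\nu)$ is an ordinal below $\nu^+$. The hulls increase with $i$ and $\nu$, and are continuous in $i$. Let $h(p)$ be the supremum of $\lambda$ and the levels occurring in $p$.

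Let $p_{i+1}$ be the $<_L$-least $q\le p_i$ in $D_i$ such that

- (a) $\operatorname{lh}(q^\xi_\nu)\ge\chi_i(\nu)$ for all $(\xi,\nu)\in\operatorname{dom}p_i$;
- (b) $\operatorname{dom}q$ contains every place of level at most $\sup(Y_i(h(p_i))\cap\kappa)$.

It exists by padding. At limits take unions. The recursion up to $i$ is definable from $x$ and $\gamma_i$, so $p_i\in Y_{i+1}(\lambda)$.

It suffices to show that the union $q$ at a limit $j\le\lambda$ is a condition. Its levels are bounded, and (C1) and (C2) hold because all levels are at least $\lambda$. For a place $(\xi,\nu)\in\operatorname{dom}q$, the hull $Y_j(\nu)$ contains $\xi$, $\nu$ and each $p_i$ with $i<j$. Hence
$$\operatorname{lh}(q^\xi_\nu)\le\chi_j(\nu).\tag{1}$$

For (C3), suppose $q^\xi$ marks $t$ at $\mu$. Then $\mu>\lambda$. Put $Y=\bigcup_{\lambda\le\nu<\mu}Y_j(\nu)$, and let $\pi:Y\to L_\beta$ be the transitive collapse. It is the identity below $\mu$. By elementarity, applied one formula at a time,
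$$\{\pi(\gamma_i):i<j\}=\{\gamma<\beta:\pi(x)\in L_\gamma\prec L_\beta\}.$$
Thus the sets $\pi[Y_j(\nu)]$, for $\nu<\mu$, can be computed from $L_\beta$ and $\pi(x)$. So can $\chi_j(\nu)$, which is the least ordinal missing from $\pi[Y_j(\nu)]$.

If $\beta<\zeta(\mu,t)$, it follows that $\chi_j{\restriction}(C_\mu\setminus\lambda)\in L_{\zeta(\mu,t)}$. Then $f^\mu_t$ eventually exceeds $\chi_j$, and by (1) the string $t$ is not marked. Therefore $\zeta(\mu,t)\le\beta$.

In particular $C_\mu\in L_\beta$, so $\mu$ is singular in $L_\beta$. It is therefore not the critical point of $\pi^{-1}$. Hence $\mu\in Y$ and $\pi(\mu)=\mu$. Also $t\in L_\beta$ has cardinality at most $\mu$ there. So $\pi^{-1}(t)$ is a string whose length belongs to the ordinal $Y\cap\mu^+$, and $\pi$ fixes it. Thus $t\in Y$, and consequently $f^\mu_t\in Y$.

Choose $i<j$ and $\nu_0<\mu$ with $\mu,f^\mu_t\in Y_i(\nu_0)$. The levels of $q^\xi$ are cofinal in $\mu$, so we may assume $h(p_i)\ge\nu_0$. By (b), $p^\xi_{i+1}$ is defined through level $\mu$. By (a), for all large $\nu\in C_\mu$,
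$$f^\mu_t(\nu)<\chi_{i+1}(\nu)\le\operatorname{lh}\big((p_{i+2})^\xi_\nu\big).$$
So $p^\xi_{i+2}$ already marks $t$, and $t\subseteq(p_{i+2})^\xi_\mu\subseteq q^\xi_\mu$. ∎

### 2.4 Cutting at a level

Let $P=P(b,d,B)$ be arbitrary, and let $\lambda=\rho^+$ be a level. Restriction to levels $\ge\lambda$ gives a poset $P^{\ge\lambda}$ to which Lemma 2 applies.

For a $P^{\ge\lambda}$-generic $H$, define $R(H)$ as follows. Its members are the restrictions to levels $<\lambda$ of those $p\in P$ such that $p^\xi_\lambda$ is defined and contained in $H^\xi_\lambda$ whenever $d(\xi)<\lambda$. They are ordered as before.

Marks depend only on tails, so the upper and lower parts interact only through (C2) at $\rho$. Splitting a condition therefore embeds a dense subset of $P$ densely into $P^{\ge\lambda}*R(\dot H)$. Indeed, given a condition in the iteration, decide its lower part and lengthen its strings at level $\lambda$ beyond all the lower restraints. This argument works over any outer model of $L$.

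At most $\rho$ coordinates have $d(\xi)<\lambda$. Hence $|R(H)|\le\lambda^+$, and there are at most $\lambda$ possibilities for the strings of a member of $R(H)$. Members with the same strings are compatible.

**Lemma 3.** Let $C\in L$ be a poset of size at most $\lambda$. Let $G\times k$ be $P\times C$-generic over $L$, and write $G=H*F$ as above. Then $\lambda^+$ and $\kappa$ are regular in $L[G,k]$, and every subset of $\lambda$ in $L[G,k]$ belongs to $L[F,k]$.

*Proof.* In $L[H]$, antichains of $R(H)\times C$ have size at most $\lambda$. So a function from $\lambda$ to the ordinals has a name consisting of $\lambda$ elements of $L$. By Lemma 2 this name is in $L$. Thus the function is in $L[F,k]$, and its range is covered by a set in $L$ of size $\lambda$. This gives the assertions about $\lambda$ and $\lambda^+$. Applying it to all larger successor levels shows that $\kappa$ is regular. ∎

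## 3. The model

For each *stage* $\alpha<\kappa$ put $\lambda_\alpha=\aleph_{\omega\alpha+1}$. The coordinates of stage $\alpha$ have $d(\xi)=\lambda_\alpha$ and are as follows.

- If $\alpha$ is even (this includes limits), they are the ordinals in $[\aleph_{\omega\alpha},\lambda_\alpha)$.
- If $\alpha=2\gamma+1$, they are $\xi(\gamma,i,j)=\aleph_{\omega\alpha}+2i+j$, for $i<\omega$ and $j<2$.

Coordinates and places of odd stages are called *odd*. A *tagging* is a partial function $B\in L$ from odd places to $2$. Write $B{\restriction}\alpha$ for its restriction to stages below $\alpha$. With $b$ the set of all these coordinates, put
$$\mathbb F_B=P(b,d,B)\times\prod_{\alpha<\kappa}^{\text{finite support}}\big(\mathrm{Col}(\omega,\lambda_\alpha^+)\times\mathrm{Col}(\omega,\lambda_\alpha^{++})\big),\qquad \mathbb F=\mathbb F_\varnothing.$$
At stage $\alpha$, a generic $G$ gives a coding generic $H_\alpha$ and surjections $k_\alpha:\omega\to\lambda_\alpha^+$ and $l_\alpha:\omega\to\lambda_\alpha^{++}$. We identify $H_\alpha$ with its base strings. Write $G_{<\alpha}$ for the part of $G$ at stages below $\alpha$.

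Define reals $c_\alpha\in2^\omega$ by recursion. Let $a_\alpha=\{\omega\gamma+i:\gamma<\alpha,\ c_\gamma(i)=1\}$.

- If $\alpha$ is even, $c_\alpha$ is the element of $L[a_\alpha,H_\alpha,k_\alpha]$ with index $l_\alpha(0)$, if that element is a real. Otherwise $c_\alpha$ is zero.
- If $\alpha=2\gamma+1$, then $c_\alpha$ canonically codes the relation $k_\alpha(m)\le k_\alpha(m')$ on $\omega$ and the sequence of reals
$$\big\langle G^{\xi(\gamma,i,c_\gamma(i))}_{\lambda_\alpha}\circ k_\alpha:i<\omega\big\rangle.$$

Put
$$W_\alpha=L[a_\alpha],\qquad X=\bigcup_{\alpha<\kappa}a_\alpha,\qquad W=L[X].$$
For $\alpha\le\beta$, the set $a_\beta$ is computed from $a_\alpha$ and the generics at stages in $[\alpha,\beta)$. The coordinates $\xi(\gamma,i,1-c_\gamma(i))$ are never consulted.

By Lemma 3 and the $\kappa$-chain condition of the collapse product, $\kappa$ is regular in $L[G]$. The odd stages make every smaller ordinal countable in $W$, so $\kappa=\omega_1^W$. By condensation, $W$ satisfies GCH, and each bounded subset of $\kappa$ in $W$ belongs to some $W_\alpha$. By Lemma 3 and condensation, $\kappa$ is inaccessible in every $W_\alpha$.

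### Copies

Let $\mathcal U$ consist of all posets $P(b,d)\times C$ where $b\subseteq\kappa$ is bounded, $d$ is as in §2.1, and $C\in L_\kappa$. No tags are prescribed. Up to isomorphism, $\mathcal U$ is closed under finite products: rename coordinates by $\xi\mapsto2\xi$ and $\xi\mapsto2\xi+1$.

Let $U=P(b,d)\times C\in\mathcal U$. Let $\gamma$ be even, with $\lambda_\gamma$ above $|C|$ and all values of $d$. Identify the coordinates of stage $\gamma$ with $\lambda_\gamma$ in increasing order. Then $H_\gamma{\restriction}b$ is $P(b,d)^{\ge\lambda_\gamma}$-generic over $W_\gamma$.

A *$\gamma$-copy of $U$* is a filter $K\subseteq U$ obtained, as in §2.4, from $H_\gamma{\restriction}b$ and a filter $F\in W_\gamma[H_\gamma,k_\gamma]$ that is $R(H_\gamma{\restriction}b)\times C$-generic over $W_\gamma[H_\gamma]$. Every $\gamma$-copy is $U$-generic over $W_\gamma$.

**Lemma 4.** Let $u\in U\in\mathcal U$, and let $\dot c\in W_\beta$ be a $U$-name for a real. For arbitrarily large even $\gamma$ there is a $\gamma$-copy $K$ of $U$ with $u\in K$ and $c_\gamma=\dot c^K$.

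*Proof.* Let $\gamma\ge\beta$ be even and large enough that $\gamma$-copies are defined and all levels of $u$ are below $\lambda_\gamma$. The poset $R(H_\gamma{\restriction}b)\times C$ has size at most $\lambda_\gamma^+$. So $k_\gamma$ adds a generic for it through any condition, and there is a $\gamma$-copy containing $u$.

Call $\tau$ *good for $\gamma$* if it is the index of $\dot c^K$ in $L[a_\gamma,H_\gamma,k_\gamma]$ for some such copy $K$. This model is constructed from a subset of $\lambda_\gamma^+$, and $\lambda_\gamma^{++}$ is regular in it by Lemma 3. Hence there is a good $\tau<\lambda_\gamma^{++}$.

Fix a name for $\dot c$ in the forcing at stages below $\beta$. Goodness then depends only on $G_{<\gamma}$, $H_\gamma$ and $k_\gamma$. Given a condition, choose a large even $\gamma$ outside the support of its collapse part. Extend it on these three factors to force that a particular $\tau<\lambda_\gamma^{++}$ is good. Then set $l_\gamma(0)=\tau$. The lemma follows by density. ∎

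## 4. Homogeneity when the tags are free

In this section a *model* is a class $L[a]$ with $a$ a bounded subset of $\kappa$. For models $M\subseteq M'$, write $M\sqsubseteq M'$ if some set-generic extension of $M'$ is a $U$-generic extension of $M$ for some $U\in\mathcal U$. This property of the extension of $M'$ is forced by a condition. Its generic can therefore be chosen over any given outer model of $M'$.

**Lemma 5.**

1. If $M\subseteq M'\subseteq M[K]$, with $K$ generic over $M$ for a member of $\mathcal U$, then $M\sqsubseteq M'$.
2. The relation $\sqsubseteq$ is transitive.
3. Suppose $M\sqsubseteq M'$, $K$ is generic over $M'$ for a member of $\mathcal U$, and $c\in M[K]$ is a real. Then $M[c]\sqsubseteq M'[c]$.
4. Suppose $W_\alpha\sqsubseteq M'$, and $x\in M'$ is generic over $W_\alpha$ for a poset $Q\in L_\kappa[a_\alpha]$. Then $W_\alpha[x]\sqsubseteq M'$.

*Proof.* (1) is the intermediate model theorem.

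(2) Suppose $M\sqsubseteq M'\sqsubseteq M''$, with $M''[F']=M'[K']$. Choose a witness $M'[F]=M[K]$ with $F$ generic over $M'[K']$. By the product lemma, $M''[F'][F]=M[K\times K']$, and $K\times K'$ is generic over $M$.

(3) Choose a witness $M'[F]=M[K_0]$ with $F$ generic over $M'[K]$. Then $K$ is generic over $M[K_0]$. So $K_0$ is generic over $M[K]$, hence over $M[c]$. Finally, $M'[c][F]=M[c][K_0]$.

(4) Write $M=W_\alpha$ and $M'[F]=M[K]$, where $K$ is generic for $P(b,d)\times C$. Take a successor level $\lambda$ above $\lambda_\alpha$, $|Q|$, $|C|$ and all values of $d$.

We claim that $P(b,d)^{\ge\lambda}$ adds no subsets of $\lambda$ to $M$. Take a generic $H'$ over $L[G_{<\alpha}]$, through an arbitrary condition. After renaming coordinates, Lemma 3 applies to $G_{<\alpha}\times H'$. Its lower part involves only $G_{<\alpha}$. So any subset of $\lambda$ in $M[H']$ belongs to $L[G_{<\alpha}]$, and hence to $M$ by mutual genericity. This proves the claim.

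Let $H$ be the part of $K$ at levels $\ge\lambda$. By the claim, $x$ is generic over $M[H]$, so $H$ is generic over $M[x]$. By §2.4, $M[K]$ is an extension of $M[H]$ by a poset of size at most $\lambda^+$. It is therefore also such an extension of $M[H][x]$. So a $\mathrm{Col}(\omega,\lambda^+)$-extension of $M[K]$ is an extension of $M[x]$ by $P(b,d)^{\ge\lambda}\times\mathrm{Col}(\omega,\lambda^+)$, which belongs to $\mathcal U$. ∎

To each projective formula $\varphi$ associate a formula $\varphi^*$ of set theory. Arithmetical formulas are unchanged, and $(\neg\varphi)^*=\neg\varphi^*$. In a model $M$, the formula $(\exists y\,\psi)^*(z)$ says:

> Some condition in some $U\in\mathcal U$ forces that there is a real $c$ with $M[c]\models\exists y\,\psi^*(z,y)$.

Here $M$ is the ground model, and $z$ is a tuple of reals.

**Proposition 6.** Suppose $G$ is $\mathbb F_B$-generic, where $B$ prescribes no tags at stages $\ge\alpha$. Call a model $M$ *closed* if $M\sqsubseteq W_\beta$ for some $\beta\ge\alpha$. For every closed $M$, every projective $\varphi$ and all reals $z\in M$,
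$$W\models\varphi(z)\iff M\models\varphi^*(z).$$

*Proof.* The forcing at the stages in a bounded interval above $\alpha$ belongs to $\mathcal U$. By Lemma 5(1),
$$W_\beta\sqsubseteq W_\gamma\qquad(\alpha\le\beta\le\gamma<\kappa).\tag{2}$$
Hence these models are closed, and a closed $M$ satisfies $M\sqsubseteq W_\gamma$ for all large $\gamma$. We use induction on $\varphi$, simultaneously for all closed $M$. Only the case $\varphi=\exists y\,\psi$ needs an argument.

Suppose $W\models\psi(z,y)$. Choose a large odd $\gamma$ with $y\in W_{\gamma+1}$ and $M\sqsubseteq W_{\gamma+1}$. Since $k_\gamma\in W_{\gamma+1}$, there is a real $c$ with $W_{\gamma+1}=L[c]=M[c]$. By induction, $M[c]\models\psi^*(z,y)$. The real $c$ belongs to an extension of $M$ by a member of $\mathcal U$. So $M\models\varphi^*(z)$.

Conversely, suppose $M\models\varphi^*(z)$. Choose $u\in U\in\mathcal U$ and a name $\dot c\in M$ for a real witnessing this. Lemma 4 gives a large even $\gamma$ with $M\sqsubseteq W_\gamma$, and a $\gamma$-copy $K\ni u$ with $c_\gamma=\dot c^K$. By Lemma 5(3),
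$$M[c_\gamma]\sqsubseteq W_\gamma[c_\gamma]=W_{\gamma+1}.$$
So $M[c_\gamma]$ is closed. It satisfies $\psi^*(z,y)$ for some $y$, and by induction $W\models\psi(z,y)$. ∎

## 5. A definable tagging that imitates free tags

Write $\Sigma^c_k$, $\Pi^c_k$ and $\Delta^c_k$ for parameter-free definability over $(L_\kappa,\in,\mathrm{Card}^L)$. The forcing $\mathbb F$, its order and its compatibility relation are $\Delta^c_1$.

Being a cardinal is $\Pi_1$. A $\Sigma^c_1$ formula holds iff it holds in some $L_\theta$ with $\theta$ a level, and such an $L_\theta$ computes cardinals correctly. Therefore
$$\Sigma^c_k\subseteq\Sigma_{k+1}^{L_\kappa}\qquad(k\ge1).\tag{3}$$

### 5.1 Sentences about the generic

Let $Z_\beta\subseteq\aleph_{\omega\beta}$ code the base strings and the functions $k_\alpha,l_\alpha$ of the stages below $\beta$. Put $\theta_\beta=\aleph_{\omega\beta+2}$ and $N_\beta=L_{\theta_\beta}[Z_\beta]$. By Lemmas 1 and 3, for any tagging and any generic,
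$$N_\beta=H(\theta_\beta)^{L[G_{<\beta}]}.$$

A *local statement* has the form
$$N_\beta\models\chi(Z_\beta,\vec\eta),\qquad\beta=\max\vec\eta+1,$$
where $\chi$ is any first-order formula and $\vec\eta$ is a tuple of ordinals below $\kappa$. A *$\Sigma_k$-sentence* is obtained from a local statement by applying $k$ alternating quantifiers over $\kappa$, beginning with $\exists$, to some of the ordinals. The other ordinals are parameters. The $\Pi_k$-sentences are defined dually, and $\varphi^-$ is the prenex negation of $\varphi$. Smaller $N_{\beta'}$ are uniformly definable in $N_\beta$, so these classes are closed under conjunction with local statements.

If $\eta$ is the Gödel code of $(\beta,\tau)$, let $w_\eta$ be the element of $W_\beta$ with index $\tau$ if it is a real, and zero otherwise. The $w_\eta$, $\eta<\kappa$, are exactly the reals of $W$. Each is uniformly definable in $N_{\beta'}$ for $\beta'>\eta$. By Shoenfield absoluteness, $N_{\beta'}$ evaluates $\Sigma^1_2$ statements about these reals correctly. Replacing the remaining real quantifiers by quantifiers over indices gives:

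> **(T)** For a $\Sigma^1_n$ formula $\varphi$, the statement $W\models\varphi(w_{\vec\eta})$ is expressed by a $\Sigma_{n-2}$-sentence, uniformly for all taggings and generics.

### 5.2 The auxiliary forcing relation

**Lemma 7.** There is a $\Sigma^c_1$ relation $e\Vdash^*\sigma$ between conditions $e\in\mathbb F$ and local statements $\sigma$, preserved under strengthening $e$, with the following property. For every tagging $B$ and every $\mathbb F_B$-generic $G$, the statement $\sigma$ is true iff $e\Vdash^*\sigma$ for some $e\in G$.

*Proof.* The usual recursion on the levels of relative constructibility translates $\sigma$ into an infinitary propositional formula in $L_\kappa$. The translation is $\Delta^c_1$. The formula is built by negations and disjunctions from the atoms
$$G^\xi_{d(\xi)}(\zeta)=1,\qquad k_\alpha(i)=\zeta,\qquad l_\alpha(i)=\zeta.$$
We identify $\sigma$ with this formula.

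Let $\lambda=\aleph_\lambda<\kappa$. A condition is *$\lambda$-flat* if its places are exactly those of level $\le\lambda$ and its collapse part uses only stages below $\lambda$. These conditions form a set in $L_\kappa$.

A *certificate* for $\sigma$ consists of such a $\lambda$, a $\lambda$-flat condition $e_0$, and sets $D^0_\psi,D^1_\psi\subseteq\mathbb F\cap L_\lambda$ for each subformula $\psi$, such that:

1. every $\lambda$-flat extension of $e_0$ is compatible with a member of $D^0_\psi\cup D^1_\psi$;
2. if $\psi$ is an atom, each member of $D^i_\psi$ explicitly gives it truth value $i$;
3. $D^i_{\neg\psi}=D^{1-i}_\psi$;
4. if $\psi=\bigvee_j\psi_j$, then $D^1_\psi=\bigcup_jD^1_{\psi_j}$, and every member of $D^0_\psi$ is incompatible with every member of $D^1_\psi$.

Put $e\Vdash^*\sigma$ if, for some certificate, $e$ extends both $e_0$ and a member of $D^1_\sigma$. This relation is $\Sigma^c_1$.

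*Soundness.* Suppose $e_0\in G$, and let $r\le e_0$ in $\mathbb F_B$. Delete from $r$ the levels above $\lambda$, the restraints at $\lambda$, and the collapse stages $\ge\lambda$. The result is a $\lambda$-flat extension of $e_0$, so it is compatible with some $s\in D^0_\psi\cup D^1_\psi$. By the criterion for unions, $r$ is compatible with $s$. Their union has the same tags as $r$, so it lies in $\mathbb F_B$.

Thus $G$ meets every $D^0_\psi\cup D^1_\psi$. By induction using 2–4, if $G$ meets $D^i_\psi$ then $\psi$ has truth value $i$.

*Existence.* In $L$, define sets $E^i_\psi\subseteq\mathbb F_B$ by rules 2–4, taking all eligible conditions at each step. Each $E^0_\psi\cup E^1_\psi$ is predense. There are fewer than $\kappa$ subformulas, and $\kappa$ is regular in $L[G]$. So there is $\theta<\kappa$ such that, with $D^i_\psi=E^i_\psi\cap L_\theta$, the filter $G$ meets every $D^0_\psi\cup D^1_\psi$.

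Some $e_0\in G$ forces this in $\mathbb F_B$. By padding we may take $e_0$ to be $\lambda$-flat with $\lambda\ge\theta$. Its $\lambda$-flat extensions have the same tags, so they lie in $\mathbb F_B$, and rule 1 follows. We have a certificate. If $\sigma$ is true, soundness shows that $G$ meets $D^1_\sigma$. ∎

Extend $\Vdash^*$ to sentences as in [KL]:

- $e\Vdash^*\exists\eta\,\varphi(\eta)$ iff $e\Vdash^*\varphi(\eta)$ for some $\eta<\kappa$.
- For a $\Pi_k$-sentence $\varphi$ with $k\ge1$, $e\Vdash^*\varphi$ iff no $e'\le e$ **in $\mathbb F$** satisfies $e'\Vdash^*\varphi^-$.

For $k\ge1$, this relation is $\Sigma^c_k$ on $\Sigma_k$-sentences and $\Pi^c_k$ on $\Pi_k$-sentences. It is preserved under strengthening, and it does not mention any tagging. Say that $e$ *decides* $\varphi$ if $e\Vdash^*\varphi$ or $e\Vdash^*\varphi^-$.

**Lemma 8.** Let $m\ge0$ and let $G$ be $\mathbb F_B$-generic. Suppose every $\Sigma_k$-sentence with $1\le k\le m$ is decided by a member of $G$. Then a $\Sigma_{m+1}$-sentence $\varphi$ is true iff $e\Vdash^*\varphi$ for some $e\in G$.

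*Proof.* Use induction on complexity, starting from Lemma 7. The existential step is immediate. For a $\Pi_k$-sentence $\varphi$ with $1\le k\le m$, exactly one of $\varphi,\varphi^-$ is $\Vdash^*$-forced by a member of $G$. By induction this is $\varphi^-$ exactly when $\varphi$ is false. ∎

### 5.3 Choosing the tags

Let $\xi$ be an odd coordinate of a stage below $\beta$. Let $Z^{-\xi}_\beta$ be $Z_\beta$ with the base string of $\xi$ replaced by zeros. For $\tau<\kappa$, let $\delta_{\xi,\beta,\tau}$ be the following $\Sigma_1$-sentence:

> If the element $r$ of $L[Z^{-\xi}_\beta]$ with index $\tau$ is a function $d(\xi)^+\to2$, then $\operatorname{dec}_\nu(r)(0)\ne G^\xi_\nu(0)$ for some level $\nu\ge d(\xi)$.

For fixed $\nu$ the statement is local, by Lemma 1.

This sentence is true for every $\mathbb F$-generic. Indeed, the generic at $\xi$ is generic over a model containing $r$, and its tags can be chosen freely by padding. By Lemma 8 with $m=0$, the set $\{e:e\Vdash^*\delta_{\xi,\beta,\tau}\}$ is dense in $\mathbb F$.

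From now on fix $n\ge3$.

**Lemma 9.** There is a $\Delta^c_{n-2}$ tagging $A$, defined at all odd places, such that:

- (a) for every $\alpha\le\kappa$ and every $\Sigma_k$-sentence $\varphi$ with $1\le k\le n-3$, the conditions deciding $\varphi$ are dense in $\mathbb F_{A\restriction\alpha}$;
- (b) for every sentence $\varphi=\delta_{\xi,\beta,\tau}$, the conditions $e\Vdash^*\varphi$ are dense in $\mathbb F_A$.

*Proof.* An *approximation* is a tagging defined on exactly the odd places with level below some bound $<\kappa$. We build an increasing $\kappa$-sequence of approximations, taking unions at limits.

List by $<_L$ the tasks $(e,\alpha,\varphi)$, where $e\in\mathbb F$ and $\varphi$ is as in (a) or (b). In case (b) put $\alpha=\kappa$. The value $\kappa$ is represented by a fixed symbol.

At a task, first extend the current approximation by zeros to an approximation $t$ covering all odd places of $e$. If the tags of $e$ disagree with $t{\restriction}\alpha$, do nothing more. Otherwise pad $e$ to a condition $e'$ by adding the missing places of $\operatorname{dom}(t{\restriction}\alpha)$, with the tags given by $t$. Ask whether some $e''\le e'$ in $\mathbb F$ satisfies $e''\Vdash^*\varphi$.

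- If so, take the first such $e''$ found in the $<_L$-search for a condition together with a witness to this fact. Extend $t$ by the tags of $e''$ at odd places of stages below $\alpha$, and then by zeros to an approximation.
- If not, keep $t$. In this case $e'\Vdash^*\varphi^-$.

Let $A$ be the union of the approximations. If $e\in\mathbb F_{A\restriction\alpha}$, then $e''$ or $e'$, respectively, is an extension of $e$ in $\mathbb F_{A\restriction\alpha}$ of the required kind.

For tasks of type (b) the answer is always yes, so the step is a terminating $\Sigma^c_1$ search. Tasks of type (a) occur only if $n\ge4$, and they ask a $\Sigma^c_{n-3}$ question. Hence the step function is $\Delta^c_{n-2}$. So are the recursion and $A$. ∎

Fix this $A$ and an $\mathbb F_A$-generic $G$ over $L$. The resulting $W$ is the model for Theorem A. It is a set-generic extension of $L$ by the intermediate model theorem.

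**Lemma 10 (transfer).** Let $\alpha<\kappa$. Every $\Sigma_{n-2}$-sentence true of $G$ is true of some $\mathbb F_{A\restriction\alpha}$-generic $G'$ with $G'_{<\alpha}=G_{<\alpha}$.

*Proof.* By Lemmas 8 and 9(a), some $e\in G$ $\Vdash^*$-forces the sentence. Force over $L[G]$ with the untagged product of the stages $\ge\alpha$, below the corresponding part of $e$. Together with $G_{<\alpha}$, this gives an $\mathbb F_{A\restriction\alpha}$-generic $G'$ containing $e$. Now apply Lemmas 8 and 9(a) to $G'$. ∎

Primes will denote objects constructed from $G'$. We have $W'_\alpha=W_\alpha$, and Proposition 6 applies to $W'$.

## 6. Regularity

**Proposition 11.** Let $M=W_\alpha$ and $Q\in L_\kappa[a_\alpha]$. Let $x\in W$ be $Q$-generic over $M$, and let $z\in M[x]$ be a tuple of reals. For every $\Sigma^1_n$ formula $\varphi$,
$$W\models\varphi(z)\iff M[x]\models\varphi^*(z).$$

*Proof.* Fix a name $\dot z\in L_\kappa[a_\alpha]$ for $z$. In the sentences below, $Q$, $\dot z$ and conditions of $Q$ are specified by their indices in $M$. Transfer does not change their meaning. Genericity over $M$ is checked in any sufficiently large $N_\beta$.

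($\Rightarrow$) Suppose $W\models\varphi(z)$, but some $q\in x$ forces $\neg\varphi^*(\dot z)$ over $M$. Choose $\beta\ge\alpha$ with $x\in W_\beta$. By (T), the following is a true $\Sigma_{n-2}$-sentence:

> There is $x'\in W_\beta$, $Q$-generic over $W_\alpha$, with $q\in x'$ and $W\models\varphi(\dot z^{x'})$.

Transfer it to $G'$ and take a witness $x'$. By (2) and Lemma 5(4), $M[x']$ is closed for $W'$. Proposition 6 gives $M[x']\models\varphi^*(\dot z^{x'})$. This contradicts $q\in x'$.

($\Leftarrow$) Write $\varphi=\exists y\,\psi$ with $\psi\in\Pi^1_{n-1}$, and suppose $M[x]\models\varphi^*(z)$. Apply Lemma 4 to a witnessing poset $U$, condition and name. We obtain an even $\gamma\ge\alpha$ with $x\in W_\gamma$, a $\gamma$-copy $K$ of $U$, and a real $y$ such that
$$c_\gamma\in M[x][K],\qquad y\in M[x][c_\gamma],\qquad M[x][c_\gamma]\models\psi^*(z,y).$$
We show that $W\models\psi(z,y)$.

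Code $K$ by its base strings and its $C$-part. Let $\tau_0,\tau_1<\kappa$ be the indices of $c_\gamma$ and $y$ in $L[a_\alpha,x,K]$. The filter $x\times K$ is generic over $M$. So some $(q,u)\in x\times K$ forces over $M$:

> $(\dagger)$ The elements $c,y$ of $L[a_\alpha,\dot x,\dot K]$ with indices $\tau_0,\tau_1$ are reals, $y\in M[\dot x][c]$, and $M[\dot x][c]\models\psi^*(\dot z,y)$.

Suppose $W\models\neg\psi(z,y)$. Then it is true of $G$ that there are $x'\in W_\gamma$, a $\gamma$-copy $K'$ of $U$, and a real $y'\in W_{\gamma+1}$ such that:

1. $x'$ is $Q$-generic over $W_\alpha$, $q\in x'$ and $u\in K'$;
2. $c_\gamma$ and $y'$ have indices $\tau_0,\tau_1$ in $L[a_\alpha,x',K']$;
3. $W\models\neg\psi(\dot z^{x'},y')$.

Here $U$ is specified by $(b,d,C)\in L_\kappa$. A $\gamma$-copy is specified by its lower filter $F$, a bounded object whose genericity over $W_\gamma[H_\gamma]$ is checked in $N_{\gamma+1}$. Membership $u\in K'$ is checked by decoding, using Lemma 1. So clauses 1 and 2 are local, and by (T) the whole assertion is a $\Sigma_{n-2}$-sentence.

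Transfer it to $G'$ and take witnesses $x',K',y'$. The copy $K'$ is generic over $W'_\gamma$, so $x'\times K'$ is generic over $M$. By $(\dagger)$,
$$M[x'][c'_\gamma]\models\psi^*(\dot z^{x'},y').$$
By (2) and Lemma 5(4), $M[x']\sqsubseteq W'_\gamma$. By Lemma 5(3), $M[x'][c'_\gamma]\sqsubseteq W'_{\gamma+1}$. Proposition 6 now gives $W'\models\psi(\dot z^{x'},y')$, contradicting clause 3. ∎

**Proof of Theorem A(1).** We follow Solovay [So]. In $W$, let $E=\{y:\varphi(y,a)\}$ with $\varphi\in\Sigma^1_n$, and choose $M=W_\alpha$ containing $a$. Since $\kappa$ is inaccessible in $M$, the set $\mathcal P(\mathbb R)^M$ is countable in $W$.

Let $Q$ be random or Cohen forcing of $M$, presented by closed sets $[q]$, with generic real $\dot y$. By Proposition 11, a real $y\in W$ that is generic over $M$ belongs to $E$ iff it belongs to the $F_\sigma$ set
$$\bigcup\{[q]:q\in Q,\ q\Vdash^M_Q\varphi^*(\dot y,a)\}.$$
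The generic reals form a conull, respectively comeager, set. So $E$ is measurable and has the Baire property.

Now let $T$ be a Sacks, Silver, Miller, Laver or Mathias condition, with $E$ a subset of the corresponding space. Increase $\alpha$ so that $T\in M$. In $M$, choose $T'\le T$ deciding $\varphi^*(\dot y,a)$. Only countably many dense sets lie in $M$. The standard fusion argument (see [I], [M]) therefore gives $T''\le T'$ in $W$ all of whose branches are generic over $M$. By Proposition 11, $[T'']$ is contained in $E$ or disjoint from $E$.

For Mathias forcing both steps can keep the stem fixed [M], so $E$ is completely Ramsey. ∎

## 7. The wellorder

For an odd coordinate $\xi$, let $\Phi(r,\xi)$ say:
$$r:d(\xi)^+\to2\quad\text{and}\quad\operatorname{dec}_\nu(r)(0)=A(\xi,\nu)\text{ for every level }\nu\ge d(\xi).$$

**Lemma 12.** In $W$, for all $\gamma<\kappa$, $i<\omega$ and $j<2$,
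$$c_\gamma(i)=j\iff\exists r\in\mathrm{HC}\ \Phi(r,\xi(\gamma,i,j)).$$

*Proof.* Put $\xi=\xi(\gamma,i,j)$. If $c_\gamma(i)=j$, then $c_{2\gamma+1}$ codes the base string of $\xi$. This string satisfies $\Phi$ by Lemma 1.

If $c_\gamma(i)\ne j$, the recursion of §3 never consults $\xi$. So $W_\beta\subseteq L[Z^{-\xi}_\beta]$ for all $\beta>2\gamma+1$. Any $r:d(\xi)^+\to2$ in $W$ therefore has some index $\tau<\kappa$ in some $L[Z^{-\xi}_\beta]$. By Lemmas 8 and 9(b), $\delta_{\xi,\beta,\tau}$ is true. Since $G^\xi_\nu(0)=A(\xi,\nu)$, the statement $\Phi(r,\xi)$ fails. ∎

**Proof of Theorem A(2).** By (3), $A$ is $\Delta_{n-1}$ over $L_\kappa$ without parameters. Since $\kappa=\omega_1^W$, it is also $\Delta_{n-1}$ over $\mathrm{HC}^W$.

The levels, the coordinates and the function $d$ are $\Delta_2$ over $\mathrm{HC}$. So is decoding, which is an absolute recursion from $r$ and $L_{\nu^{+++}}$. As $n-1\ge2$, the relation $\Phi$ is $\Pi_{n-1}$ over $\mathrm{HC}$.

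By Lemma 12, the relation "$c_\gamma(i)=j$" is $\Sigma_n$ over $\mathrm{HC}$. Countably many witnesses can be collected into one element of $\mathrm{HC}$. Hence the function $\eta\mapsto X\cap\eta$, for $\eta<\omega_1$, has a $\Sigma_n$ graph. So does the function $\eta\mapsto L_\eta[X]$.

Order the reals by the canonical wellorder of $L[X]$. The statements "$y$ precedes $y'$" and "$s$ enumerates the predecessors of $y$" are verified by exhibiting a suitable $L_\eta[X]$ together with $X\cap\eta$. They are therefore $\Sigma_n$ over $\mathrm{HC}$, that is, lightface $\Sigma^1_{n+1}$. So this is a good $\Delta^1_{n+1}$ wellorder of length $\omega_1$.

The usual recursion along it produces a lightface $\Delta^1_{n+1}$ Bernstein set, in Cantor space or in Baire space. A Bernstein set has none of the seven properties. ∎

**Proof of Theorem C.** In $L$, carry out the construction of Lemma 9 with tasks of type (a) for all $k\ge1$, dropping the definability bound. Then Lemma 10 and Proposition 11 hold for every $n$, so all projective sets of $W$ have the seven properties. Lemma 12 still holds, and it defines $X$ from $\mathrm{HC}^W$ and the set $A\in L$. Hence $X\in L(\mathbb R)^W$, and $W=L[X]=L(\mathbb R)^W$. ∎
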